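\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{realthm}{Realization Theorem}
\newtheorem*{synththm}{Synthesis Theorem}
\newtheorem*{berncor}{Bernoulli Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem*}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\tm}{\mathfrak{t}}
\newcommand{\ds}{\mathfrak{d}}
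\newcommand{\CH}{\mathrm{CH}}

\begin{document}

\title[Conservative synthesis of total renormalizations]
{Conservative synthesis of total renormalizations near the identity of a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve, on tori and in the conservative category, the inverse problem for the renormalization of maps close to the identity. Every smooth volume-preserving diffeomorphism of $\TT^d$, $d\geq2$, isotopic to the identity is a total renormalization of volume-preserving diffeomorphisms arbitrarily $C^\infty$-close to the identity. For $d=2$ this answers the area-preserving case of a question of Berger, Gourmelon and Helfter on the only closed surface it concerns. When the prescribed map is a product of trigonometric shears, the realization can be taken holomorphic and close to the identity on any given complex strip. Its Fatou coordinate comes from the fixed point of a Cauchy--Heine transform. As a consequence every translation of $\TT^2$ is a limit, on any complex strip, of real-analytic diffeomorphisms which are Bernoulli for the Lebesgue measure.
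\end{abstract}

\maketitle

\section{Introduction}

In 1971 D.~\textsc{Ruelle} and F.~\textsc{Takens}~\cite{RT} observed that a map close to the identity may hide a prescribed dynamics in one of its first-return maps. Their perturbations were small only in a regularity bounded by the dimension. D.~\textsc{Turaev}~\cite{Tur} removed this limitation for a dense set of prescribed dynamics. P.~\textsc{Berger}, N.~\textsc{Gourmelon} and M.~\textsc{Helfter}~\cite{BGH} then removed it for all of them, and with a return domain met by every orbit. Their construction enlarges an iterate of that domain, which a conservative map cannot do. This paper deals with the conservative problem they left open.

\subsection{Total renormalization and inverse problem}

Let $g$ and $G$ be diffeomorphisms of a compact manifold $V$. Following~\cite{BGH}, we call $G$ a \textbf{total renormalization} of $g$ if there are a domain $\Delta\subsetneq V$ and a bijective local diffeomorphism $H:\Delta\to V$, the \textbf{rescaling map}, such that:
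\begin{itemize}
\item the first-return time $\tau$ of $g$ to $\Delta$ is bounded and $G=H\circ g^{\tau}\circ H^{-1}$;
\item the forward iterates of $\Delta$ cover $V$.
\end{itemize}
Here, as in~\cite{BGH}, $\Delta$ will be a half-open slab lying between a hypersurface and its image by $g$.

Write $\TT:=\rr/\zz$. Theorem~B of~\cite{BGH} states that on $V=\TT\times M$, with $\dim M\geq1$, every diffeomorphism compactly isotopic to the identity is a total renormalization of maps arbitrarily close to the identity. Its authors ask whether this remains true in the area-preserving or symplectic categories. The only closed surface of that form is $\TT^2$, and we consider the question on all tori.

\begin{problem*}
Given a volume-preserving diffeomorphism $G$ of $\TT^d$ isotopic to the identity, to find a \emph{volume-preserving} diffeomorphism $g$, as close to the identity as we please, of which $G$ is a total renormalization.
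\end{problem*}

\subsection{Statement of the main results}

Throughout, $d\geq2$ and ``volume'' means the Lebesgue measure. The problem always has a solution.

\begin{realthm}
Let $G$ be a volume-preserving $C^\infty$ diffeomorphism of $\TT^d$ isotopic to the identity. Every $C^\infty$ neighborhood of the identity contains a volume-preserving diffeomorphism of which $G$ is a total renormalization. The rescaling map is smooth and has constant Jacobian.
\end{realthm}

We derive this statement from an analytic one. Say that $\kappa\in\zz^d$ is \textbf{admissible} if exactly one of its first two entries is nonzero. A \textbf{shear} is a map
\begin{equation}\label{eq:shear}
\sigma(Z)=Z+v\cos2\pi(\kappa\cdot Z+\alpha),\qquad \kappa\text{ admissible},\quad v\in\rr^d,\quad\kappa\cdot v=0,\quad\alpha\in\rr .
\end{equation}
It preserves the volume and is the time-$1$ map of the \textbf{shear field} $\sigma-\id$. Let $\mathcal S$ be the group generated by shears and translations, and let $\BB_\rho:=\{p\in\cc^d:|\Im p|<\rho\}$.

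\begin{synththm}
Let $G\in\mathcal S$ and $\rho,\varepsilon>0$. There exists a volume-preserving real-analytic diffeomorphism $g$ of $\TT^d$ such that:
\begin{enumerate}
\item a lift of $g$ is holomorphic on $\BB_\rho$ and satisfies $|g-\id|<\varepsilon$ there;
\item $G$ is a total renormalization of $g$, through a real-analytic rescaling map with constant Jacobian.
\end{enumerate}
\end{synththm}

\begin{rem}
~
\begin{enumerate}
\item For $d=2$ the closure of $\mathcal S$ in the analytic topology contains all real-analytic Hamiltonian diffeomorphisms~\cite{BTgen}. D.~\textsc{Turaev} asks whether a dense set of analytic diffeomorphisms of the ball are renormalizations of analytic maps close to the identity (see~\cite{BGH}). The Synthesis Theorem is the counterpart of that statement for Hamiltonian maps of $\TT^2$.
\item We do not treat manifolds other than tori (in particular the annulus and the ball), finitely smooth $G$, or symplectic forms in dimension at least $4$. Nor do we claim that the Synthesis Theorem holds for every analytic $G$.
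\end{enumerate}
\end{rem}

\subsubsection{About the model}

For $d=2$ the map $g$ is a perturbation of a slow drift
\[
(x,y)\longmapsto\Big(x+\frac1n\,,\;y+\Omega\Big),
\]
where $n$ is large and the small frequency $\Omega$ depends on $x$. As $x$ travels around the circle, $\Omega$ crosses the resonant values $\frac1k$ and $\frac1{k+1}$ many times, and each shear composing $G$ is inserted at one of these crossings. That a slow passage through a resonance produces a phase-dependent kick is classical in averaging theory (A.~\textsc{Neishtadt}~\cite{Nei}). Our task is to prescribe the kicks exactly. Because of the drift, $g$ is not Hamiltonian.

\subsubsection{Link with spherical synthesis and earlier work}

The method comes from L.~\textsc{Teyssier}'s synthesis of parabolic germs~\cite{Tey}, which draws on~\cite{ST} and on J.~\textsc{\'Ecalle}'s twist parameter~\cite{Eca}. The unknown is a Fatou coordinate rather than the map. Its prescribed transition maps form a non-linear Cousin problem, which is solved by iterating a Cauchy--Heine transform. The model carries a large parameter, tuned so that the data become small on the cuts.

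Our maps have no fixed point at which the data could be flat, and a shear is not small anywhere along the real domain. We therefore split each cosine into two exponentials and carry them on two arcs through a resonance, as in the steepest descent method of P.~\textsc{Deift} and X.~\textsc{Zhou}~\cite{DZ}. On these arcs the data are narrow Gaussians. This is enough for a contraction because a shear does not act on its own argument, a feature shared with the integral equation of~\cite{GMN}.

The closest conservative results concern renormalization on a periodic ball, which is never total. S.~\textsc{Gonchenko}, D.~\textsc{Turaev} and L.~\textsc{Shilnikov}~\cite{GTS} realize a dense set of area-preserving maps of the disc. B.~\textsc{Fayad} and M.~\textsc{Saprykina}~\cite{FS} realize all conservative maps of the $d$-ball, by perturbations of the identity which are small in class $C^d$ only.

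\subsection{Bernoulli maps}

Answering a question of J.-P.~\textsc{Thouvenot}, \cite[Corollary~C]{BGH} provides $C^\infty$ maps of $\TT^2$ close to the identity which are ergodic and hyperbolic for some smooth volume form, depending on the map. We can impose both the Lebesgue measure and the analytic topology.

\begin{berncor}
Let $T$ be a translation of $\TT^2$, for instance the identity, and let $\rho,\varepsilon>0$. There is an area-preserving real-analytic diffeomorphism $g$, holomorphic on $\BB_\rho$ with $|g-T|<\varepsilon$ there, which has nonzero Lyapunov exponents almost everywhere and is Bernoulli for the Lebesgue measure.
\end{berncor}

By comparison, the area-preserving maps near the identity built by P.~\textsc{Berger} and D.~\textsc{Turaev}~\cite{BT} are $C^\infty$, and are shown to be hyperbolic only on the orbit of a small island. The analytic examples of M.~\textsc{Gerber}~\cite{Ger} and P.~\textsc{Berger}~\cite{Ber} are not perturbations of the identity.

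\subsection{Structure of the article and summary of the proofs}

\begin{enumerate}
\item Section~\ref{sec:reduction} reduces the problem to finding a Fatou coordinate with prescribed monodromy.
\item Section~\ref{sec:synthesis} builds it for $G\in\mathcal S$. The size required of the large parameter is polynomial in the complexity of $G$ when the strip is thin (Proposition~\ref{prop:effective}).
\item Section~\ref{sec:realization} shows that a smooth $G$ is approximated by elements of $\mathcal S$ faster than any power of their complexity. The remaining error is then small enough to be absorbed by a cut-off.
\item Section~\ref{sec:corollary} finds a Bernoulli map inside $\mathcal S$ and synthesizes it.
\end{enumerate}

\subsection{Notations}
\begin{itemize}
\item $(e_i)$ is the canonical basis of $\cc^d$, $|\cdot|$ is the sup norm and $T_\beta$ is the translation by $\beta$.
\item The map $g$ acts on points $p=(x,y,z)\in\cc\times\cc\times\cc^{d-2}$, and $G$ acts on points $Z=(Z_1,\dots,Z_d)$.
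\item A map of $\TT^d$ close to the identity is identified with its lift close to the identity.
\end{itemize}

\section{Reduction}\label{sec:reduction}

\subsection{Straightening a density}

We use the classical triangular map of Knothe as an explicit form of Moser's theorem. Let $J$ be a smooth, positive, $\zz^d$-periodic function. Let $J_i(p_1,\dots,p_i)$ be its mean over the last $d-i$ variables, and let $\eta_J$ be the map whose $i$-th component is
\[
\int_0^{p_i}\frac{J_i(p_1,\dots,p_{i-1},s)}{J_{i-1}(p_1,\dots,p_{i-1})}\,\dd s .
\]

\begin{lem}\label{lem:knothe}
The map $\eta_J$ is a diffeomorphism commuting with integer translations, and $\det\DD\eta_J=J/J_0$. It is unchanged if $J$ is multiplied by a constant, and $\eta_J\to\eta_1=\id$ in $C^r$ when $J\to1$ in $C^r$. If $J$ is holomorphic on $\BB_\rho$ with $|J-1|\leq\varepsilon\leq\frac12$, then $\eta_J$ is holomorphic there with $|\eta_J-\id|\leq4(1+\rho)\varepsilon$.
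\end{lem}

\begin{proof}
The integrand is positive, periodic and has mean $1$ in $s$. The Jacobian matrix is triangular with diagonal $(J_i/J_{i-1})_i$. In the last case $|J_i/J_{i-1}-1|\leq4\varepsilon$, and by periodicity one integrates along a path of length at most $1+\rho$.
\end{proof}

\subsection{Fatou coordinates}

Fix an integer $k\geq1$ and put
\[
w:=e_1+e_2,\qquad\tm(Z):=(k+1)Z_1-kZ_2 .
\]
Then $\tm(w)=1$. The vectors $a_2:=ke_1+(k+1)e_2$ and $a_i:=e_i$, $i\geq3$, form a basis of the lattice $\Lambda:=\zz^d\cap\ker\tm$.

\begin{defn}
Let $\widehat G$ be a lift of a diffeomorphism $G$ of $\TT^d$ homotopic to the identity, with $\tm\circ\widehat G\leq\tm-2$. A \textbf{Fatou coordinate with monodromy} $\widehat G$ is a local diffeomorphism $F:\rr^d\to\rr^d$ such that
\begin{equation}\label{eq:fatou}
F(p-e_1)=\widehat G(F(p)),\qquad F(p+e_i)=F(p)+a_i\quad(i\geq2).
\end{equation}
\end{defn}

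\begin{prop}\label{prop:reduction}
Let $F$ be a Fatou coordinate with monodromy $\widehat G$.
\begin{enumerate}
\item $F$ is a diffeomorphism, and $g_F:=F^{-1}\circ T_w\circ F$ induces a diffeomorphism of $\TT^d$.
\item $G$ is a total renormalization of $g_F$, with rescaling map induced by $F$.
\item If $G$ preserves the volume then $J:=|\det\DD F|$ is periodic. The map $F\circ\eta_J^{-1}$ is a Fatou coordinate with the same monodromy and constant Jacobian, and the associated map $\eta_J\circ g_F\circ\eta_J^{-1}$ preserves the volume.
\end{enumerate}
\end{prop}

\begin{proof}
(1) $F$ induces a local diffeomorphism $\rr\times\TT^{d-1}\to\rr^d/\Lambda$. By~\eqref{eq:fatou} we have $\tm\circ F\to\pm\infty$ as $x\to\pm\infty$, so this map is proper, hence a covering. It is bijective on fundamental groups, hence a diffeomorphism, and so is its lift $F$. Since $\widehat G$ commutes with integer translations, so does $g_F$.

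(2) Through $F$ the torus is the quotient of $\rr^d/\Lambda$ by $\widehat G$, on which $g_F$ acts as $T_w$. For $Z$ in the slab $\Delta:=\{0\leq\tm<1\}/\Lambda$ the integers $i_j:=-\lfloor\tm(\widehat G^jZ)\rfloor$, $j\in\zz$, satisfy $i_0=0$ and $i_{j+1}\geq i_j+2$. Thus $\Delta$ embeds in the quotient as a proper subset, and $Z+iw$ represents a point of $\Delta$ exactly when $i$ is one of the $i_j$. The first return occurs at the bounded time $i_1$, at the point $\widehat G(Z)+i_1w$. The projection $\Delta\to\rr^d/\zz^d$ is a bijective local diffeomorphism which conjugates this return map to $G$. Finally every point of the quotient has a representative with $\tm\geq0$, so it lies in a forward iterate of $\Delta$.

(3) This follows from~\eqref{eq:fatou} and Lemma~\ref{lem:knothe}.
\end{proof}

\section{Synthesis}\label{sec:synthesis}

The inverse of a shear and its conjugates by translations are shears. Hence every $G\in\mathcal S$ can be written, for all large $q$, as
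\begin{equation}\label{eq:word}
G=T_\beta\circ\sigma_q\circ\dots\circ\sigma_1,\qquad|\beta|\leq1,
\end{equation}
where the data $(\kappa_j,v_j,\alpha_j)$ of $\sigma_j$ satisfy $|\kappa_j|,|v_j|\leq q$ (we allow $v_j=0$). We then say that $G$ has \textbf{complexity} at most $q$.

Choose an integer $k\geq q$ and a number $R\geq2$ such that
\begin{equation}\label{eq:hyp}
\cosh(10\pi q\rho)\leq\frac R2,\qquad\text{where }\rho:=\frac R{k^2}.
\end{equation}
We use $x$ and $u:=2\pi qx$ interchangeably, and define
\[
\Omega(u):=\frac{k+\frac12+\cos u}{k(k+1)},\qquad g_\infty(x,y,z):=(x,\,y+\Omega(u),\,z).
\]
Here is the effective form of the Synthesis Theorem. The integer $\nu$ plays the part of the twist.

\begin{prop}\label{prop:effective}
There are constants $c=c(d)\geq1$ and $C=C(d,R)\geq1$ with the following property. For every integer $\nu\geq Ck^c$, some lift $\widehat G$ of $G$ with $\tm\circ\widehat G\leq\tm-3$ is the monodromy of a real-analytic Fatou coordinate $F$ with constant Jacobian, such that:
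\begin{enumerate}
\item $g_F$ is holomorphic on $\BB_\rho$, where $|g_F-g_\infty|\leq Ck^c\nu^{-1/2}$;
\item the set $\Delta':=\{|\tm\circ F|\leq3\}$ is contained in $\{|x|<\frac14\}$;
\item for $s\geq1$, the derivatives of order $s$ of $F$ on $\Delta'$, and of $F^{-1}$ on $F(\Delta')$, are bounded by $C_s\nu^{c_s}$, with constants depending only on $s$, $d$ and $R$.
\end{enumerate}
\end{prop}

The Synthesis Theorem follows at once. Given $G$, $\rho$ and $\varepsilon\leq\rho$, take $k\geq q$ so large that $\frac1k$ and $k^{-2}\cosh(10\pi q\rho)$ are at most $\frac\varepsilon4$, and set $R:=k^2\rho$. Then~\eqref{eq:hyp} holds and $|\Omega|\leq\frac\varepsilon2$ on $\BB_\rho$. It remains to take $\nu$ large.

\smallskip
\emph{Convention for this section.} The letters $C$ and $c$ denote varying constants depending only on $(d,R)$ and on $d$ respectively. We write $A=O(B)$ for $|A|\leq Ck^cB$. We always assume $\nu\geq Ck^c$ for suitable constants. With
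\[
N:=\frac\nu{\pi q},\qquad h:=\frac1{k\sqrt N},
\]
any quantity which is $O(h)$ can therefore be supposed as small as needed. Note that $1/N=O(h^2)$ and $h=O(\nu^{-1/2})$. The three technical lemmas below are proved in Section~\ref{subsec:lemmas}.

\subsection{Choice of the model and of the arcs}

Put $k_1:=k$, $k_2:=k+1$ and
\[
\varphi_1(u):=\frac u2-\sin u,\qquad\varphi_2(u):=-\frac u2-\sin u .
\]
The \textbf{model Fatou coordinate} is
\[
F^0(x,y,z):=\Big(k_1\big(y+N\varphi_1(u)\big),\;k_2\big(y+N\varphi_2(u)\big),\;z\Big)-x\beta .
\]
With $\mu:=\nu(k_1e_1-k_2e_2)\in\zz^d$ it satisfies
\begin{equation}\label{eq:periods}
F^0(p+e_1)=F^0(p)+\mu-\beta,\qquad F^0(p+e_i)=F^0(p)+a_i\quad(i\geq2).
\end{equation}
Set $n:=\tm(\mu-\beta)=2k_1k_2\nu-\tm(\beta)$. For $Z=F^0(p)$ we find
\[
\tm(Z)=nx,\qquad Z_2-Z_1=y-N\big((k+\tfrac12)u+\sin u\big)-(\beta_2-\beta_1)x .
\]
Hence $F^0$ is an automorphism of $\cc^d$, with Jacobian $n$. Consider the model map $g_0:=(F^0)^{-1}\circ T_w\circ F^0$. The difference $g_0-\id$ depends only on $x$, and
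\begin{equation}\label{eq:g0}
g_0=g_\infty+O(h^2)\qquad\text{for }|\Im u|\leq b:=40R .
\end{equation}

Let $\iota=\iota_j\in\{1,2\}$ be the index for which $\kappa_{j,\iota}\neq0$. The cosine being even, we may assume $\kappa_{j,\iota}>0$. We place the $j$-th shear at the point
\[
c_j:=2\pi(j-1)+\frac{\iota_j\pi}3,\qquad\text{where}\quad\varphi_\iota'(c_j)=0\quad\text{and}\quad k_\iota\Omega(c_j)=1 .
\]
Its phase in the model is
\begin{equation}\label{eq:phase}
\kappa_j\cdot F^0=N_j\varphi_\iota(u)+\ell_j(y,z)-(\kappa_j\cdot\beta)x,
\end{equation}
where $N_j:=\kappa_{j,\iota}k_\iota N\in[N,2k^2N]$ and $\ell_j(y,z):=\kappa_j\cdot(k_1y,k_2y,z)$. We split the shear by setting
\[
E_j^\pm(Z):=\tfrac12\exp\big(\pm2\ii\pi(\kappa_j\cdot Z+\alpha_j)\big),\qquad\sigma_j^\pm:=\id+v_jE_j^\pm .
\]
The $\sigma_j^\pm$ are automorphisms of $\cc^d$ with Jacobian $1$. They preserve $\kappa_j\cdot Z$, commute with each other and with integer translations, and $\sigma_j=\sigma_j^+\circ\sigma_j^-$.

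Each factor gets its own arc, oriented upwards:
\[
\Gamma_j^\pm:=\big\{2\pi(j-1)+a^\pm(s)+\ii s:|s|\leq b\big\},
\]
where
\[
a^\pm(s):=\arccos\Big((-1)^{\iota-1}\frac s{2\sinh s}\mp\frac{\tanh s}4\Big).
\]
The argument of $\arccos$ stays in $[-\frac34,\frac34]$. So $\Gamma_j^+$ and $\Gamma_j^-$ are smooth graphs over the imaginary part, complex conjugate to each other, which cross the real axis at $c_j$. They are compactly contained in the rectangle
\[
U_j:=\{0<\Re u-2\pi(j-1)<\pi,\ |\Im u|<b+1\}.
\]
Write $Y_r:=\{(y,z):|\Im y|,|\Im z|<r\rho\}$. The arcs are chosen for the sake of the next estimate.

\begin{lem}\label{lem:gauss}
There is $C_0=C_0(d,R)$ such that, for $u$ within distance $20h$ of $\Gamma_j^\pm$ and $(y,z)\in Y_8$,
\[
|E_j^\pm\circ F^0|\leq C_0\gamma_j(u),\qquad\text{where }\gamma_j(u):=\exp\big(-N|u-c_j|^2/C_0\big).
\]
\end{lem}

We look for $F=F^0+f$, with $f$ periodic and holomorphic off the arcs, which solves the non-linear Cousin problem
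\begin{equation}\tag{$\star$}
F_{\mathrm{right}}=\sigma_j^\pm\circ F_{\mathrm{left}}\qquad\text{across }\Gamma_j^\pm .
\end{equation}

\subsection{Cauchy--Heine transform}

For $\chi$ holomorphic on $U_j$ define
\[
\CH_j^\pm\chi(u):=\frac1{2\ii\pi}\int_{\Gamma_j^\pm}\chi(\xi)K(u-\xi)\,\dd\xi,\qquad K(\xi):=\frac1{2q}\cot\frac\xi{2q}.
\]
This function is $2\pi q$-periodic and holomorphic off $\Gamma_j^\pm+2\pi q\zz$. By the residue formula, its restrictions to the left and to the right of the arc both extend holomorphically to $U_j\cap\{|\Im u|<b\}$, and
\begin{equation}\label{eq:jump}
(\CH_j^\pm\chi)_{\mathrm{right}}-(\CH_j^\pm\chi)_{\mathrm{left}}=\chi .
\end{equation}
Let $D\subset\{|\Im u|<b-1\}$ be a disc of radius $8h$. If $D$ meets $\Gamma_j^\pm+2\pi q\zz$, a \textbf{branch} of $\CH_j^\pm\chi$ on $D$ is either of the two extensions. Otherwise it is the function itself. Let $\ds_j(u)$ be the distance from $u$ to $c_j+2\pi q\zz$.

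\begin{lem}\label{lem:CH}
Assume that $|\chi|\leq M\gamma_j$ within distance $20h$ of $\Gamma_j^\pm$. Then:
\begin{enumerate}
\item $\CH_j^\pm\chi=O(Mh)$ on $U_i$ for $i\neq j$;
\item every branch satisfies $(h+\ds_j)\,\CH_j^\pm\chi=O(Mh)$.
\end{enumerate}
\end{lem}

\subsection{Convergence of the fixed-point method}

Let $\mathcal B$ be the closed unit ball, for the sup norm, in the space of tuples $\phi=(\phi_1,\dots,\phi_q)$ such that $\phi_j$ is holomorphic on $U_j\times Y_8$, is $\zz^{d-1}$-periodic in $(y,z)$ and is real at real points. Treating $(y,z)$ as a parameter, set
\[
I_j[\phi]:=\sum_\pm\CH_j^\pm\Big((E_j^\pm\circ F^0)\,\ee^{\pm2\ii\pi\phi_j}\Big),\qquad
\mathcal C(\phi)_j:=\sum_{i\neq j}(\kappa_j\cdot v_i)\,I_i[\phi]\Big|_{U_j\times Y_8}.
\]

\begin{prop}\label{prop:fixed}
The map $\mathcal C$ has a unique fixed point $\phi\in\mathcal B$, and $\phi=O(h)$. The map
\[
F:=F^0+f,\qquad f:=\sum_jv_jI_j[\phi],
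\]
solves $(\star)$ and commutes with complex conjugation.
\end{prop}

\begin{proof}
Complex conjugation exchanges $E_j^+$ with $E_j^-$, and $\Gamma_j^+$ with $\Gamma_j^-$. It reverses both the orientation of the arcs and the sign of $2\ii\pi$. Hence it exchanges the two terms of $I_j[\phi]$, and $\mathcal C$ preserves realness.

By Lemmas~\ref{lem:gauss} and~\ref{lem:CH}(1) we have $\mathcal C(\phi)=O(h)$ on $\mathcal B$. Since $|\ee^{\pm2\ii\pi\phi_j}-\ee^{\pm2\ii\pi\phi_j'}|\leq2\pi\ee^{2\pi}|\phi_j-\phi_j'|$, the same lemmas show that $\mathcal C$ is $O(h)$-Lipschitz. Banach's theorem applies.

Because $\kappa_j\cdot v_j=0$, the fixed-point equation says that $\kappa_j\cdot f=\phi_j$ on $U_j\times Y_8$. Therefore $(E_j^\pm\circ F^0)\,\ee^{\pm2\ii\pi\phi_j}=E_j^\pm\circ F$, and~\eqref{eq:jump} becomes $(\star)$.
\end{proof}

\subsection{The synthesized map}

Let $u_*=2\pi qx_*$ with $|\Im x_*|<4\rho$. For $r\leq8$ introduce the convex domains and the norm
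\[
W_r:=\{|u-u_*|<rh\}\times Y_r,\qquad\|(x,y,z)\|:=\max\Big\{\frac{|u|}h,\frac{|y|}\rho,\frac{|z|}\rho\Big\}.
\]
On $W_8$ we have $|\Im u|<10\pi q\rho<b-1$. Then~\eqref{eq:hyp} gives $|\Im\Omega|\leq\rho/2$, so that by~\eqref{eq:g0}
\begin{equation}\label{eq:room}
g_0(W_r)\subset W_{r+2/3}\qquad(r\leq7).
\end{equation}
A branch of $F$ on $W_8$ is obtained by choosing a branch of each Cauchy--Heine integral.

\begin{lem}\label{lem:local}
Every branch $F$ on $W_8$ has the following properties.
\begin{enumerate}
\item $F$ is injective on $W_6$, where $\det\DD F=n(1+O(h))$.
\item There is a holomorphic map $g:W_4\to W_6$ with $F\circ g=F+w$ and $\|g-g_0\|=O(h)$.
\item If $u_*=0$ then $\Phi:=(F^0)^{-1}\circ F$ satisfies $\|\Phi-\id\|=O(h)$ on $W_8$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:effective}]
By $(\star)$ and~\eqref{eq:periods}, two branches of $F$ differ on their common domain by left composition with maps $\sigma_j^\pm$, their inverses, or conjugates of these by translations. All such maps commute with $T_w$ and have Jacobian $1$. So neither the equation $F\circ g=F+w$ nor the function $J:=\frac1n\det\DD F$ depends on the branch.

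Let $p$ belong to two of the domains $W_4$. The two values $g(p)$ given by Lemma~\ref{lem:local} are $O(h)$-close to $g_0(p)$ for $\|\cdot\|$, so they lie in both domains $W_6$. They are equal by injectivity. We obtain holomorphic $g$ and $J$ on $\BB_{4\rho}$, with
\[
g=g_\infty+O(h),\qquad J=1+O(h).
\]
The same uniqueness shows that $g$ commutes with complex conjugation and with integer translations.

Now restrict to real points with $x$ in a small neighborhood of $[0,1]$. Put $\widetilde F:=F$ for $u<c_1$, and
\[
\widetilde F:=(\sigma_j\circ\dots\circ\sigma_1)^{-1}\circ F
\]
for $c_j<u<c_{j+1}$ (for $u>c_q$ if $j=q$). At $c_j$ the real axis passes from the left to the right of both arcs $\Gamma_j^\pm$, so $F$ gets composed with $\sigma_j$. Hence $\widetilde F$ extends analytically across each $c_j$, and it is a local diffeomorphism by Lemma~\ref{lem:local}(1). By~\eqref{eq:periods}, for $x$ near $1$,
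\[
\widetilde F(p-e_1)=\widehat G(\widetilde F(p)),\qquad\widehat G:=T_{\beta-\mu}\circ\sigma_q\circ\dots\circ\sigma_1 .
\]
This identity extends $\widetilde F$ to $\rr^d$. The map $\widehat G$ lifts $G$, and $\tm\circ\widehat G-\tm=-n+O(1)\leq-3$. The relations~\eqref{eq:fatou} for $i\geq2$ hold because $f$ is periodic and shears commute with integer translations. Thus $\widetilde F$ is a Fatou coordinate with monodromy $\widehat G$. Locally it is a branch of $F$ composed with a map commuting with $T_w$, so $g_{\widetilde F}=g$.

The required coordinate is $\widetilde F\circ\eta_J^{-1}$. Lemma~\ref{lem:knothe} gives $\eta_J=\id+O(h)$ on $\BB_{4\rho}$, hence $\eta_J^{-1}=\id+O(h)$ on $\BB_{2\rho}$. It follows that $\eta_J\circ g\circ\eta_J^{-1}=g_\infty+O(h)$ on $\BB_\rho$, which is (1).

Take finally $u_*=0$. The map $(F^0)^{-1}$ sends the real slab $\{|\tm|\leq3\}$ onto $\{|x|\leq3/n\}\subset W_1$. By Lemma~\ref{lem:local}(3), on that slab $\widetilde F^{-1}=\Phi^{-1}\circ(F^0)^{-1}$, with values in $W_2$. This gives (2). Item (3) follows from the explicit form of $(F^0)^{\pm1}$ and from Cauchy's estimates for $\Phi^{\pm1}$ and $\eta_J^{\pm1}$.
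\end{proof}

\subsection{Proof of the lemmas}\label{subsec:lemmas}

\subsubsection{Proof of Lemma~\ref{lem:gauss}}

We have $\Im\varphi_\iota(a+\ii s)=(-1)^{\iota-1}\frac s2-\cos a\sinh s$. At the point $\xi\in\Gamma_j^\pm$ of height $s$ this yields
\[
\pm\Im\varphi_\iota(\xi)=\tfrac14\tanh s\,\sinh s\geq|\xi-c_j|^2/C .
\]
Let $|u-\xi|\leq20h$. Since $\varphi_\iota'(c_j)=0$, we have $|\varphi_\iota(u)-\varphi_\iota(\xi)|\leq Ch(|\xi-c_j|+h)$. Therefore
\[
\pm\Im\varphi_\iota(u)\geq|u-c_j|^2/C-Ch^2 .
\]
Now $N_j\geq N$ and $N_jh^2\leq2$. The other two terms of~\eqref{eq:phase} have bounded imaginary part, since $|\Im\ell_j|\leq Ck^2\rho=CR$ and $|(\kappa_j\cdot\beta)\Im x|\leq d(b+1)$. The estimate follows.\qed

\subsubsection{Proof of Lemma~\ref{lem:CH}}

For $|\Im\xi|\leq2b+2$ we have $|K(\xi)|\leq C/\operatorname{dist}(\xi,2\pi q\zz)$. The arc is a $C$-Lipschitz graph over the imaginary part, and $|\xi-c_j|\geq|\Im\xi|$. Hence along the arc
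\begin{equation}\label{eq:moments}
\int\gamma_j\,|\dd\xi|=O(h),\qquad\int|\xi-c_j|\,\gamma_j\,|\dd\xi|=O(h^2).
\end{equation}
Item (1) follows, because $U_i$ is at distance at least $\pi$ from $\Gamma_j^\pm+2\pi q\zz$.

For (2), take first $u$ off the arc with $|\Im u|<b-1$. By periodicity we may assume $|\Re u-c_j|\leq\pi q$. Then $\ds_j(u)=|u-c_j|$, and $|K(u-\xi)|\leq C/|u-\xi|$ for $\xi$ near the arc. Slide the arc horizontally by $h$, away from $u$, and join the old endpoints to the new ones by segments. The integral is unchanged. On the new contour~\eqref{eq:moments} still holds and $|u-\xi|\geq h/C$, so that
\[
(h+|u-c_j|)\,|K(u-\xi)|\leq C\Big(1+\frac{|\xi-c_j|}h\Big).
\]
Integration gives the bound for $\CH_j^\pm\chi$. A branch differs from this function by $0$ or $\pm\chi$, the latter only within distance $16h$ of the arc. Since $(h+|u-c_j|)\gamma_j=O(h)$, the bound holds for the branch too.\qed

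\subsubsection{Proof of Lemma~\ref{lem:local}}

Choose $j$ minimizing $\ds_j(u_*)$, and let $\iota:=\iota_j$. On $W_8$ we have $\ds_j\leq C$, and $\ds_i\geq1$ for $i\neq j$. Let $I$ be the branch of $I_j[0]$ matching the chosen branch of $F$. By~\eqref{eq:phase} and Lemma~\ref{lem:CH}(2),
\begin{equation}\label{eq:I}
I=\sum_\pm\ee^{\pm2\ii\pi\ell_j(y,z)}A^\pm(u),\qquad(h+\ds_j)A^\pm=O(h).
\end{equation}
We apply the same lemma to the $I_i[\phi]$ with $i\neq j$, and to $I_j[\phi]-I_j[0]$, for which $M=O(h)$. This gives, on $W_8$,
\begin{equation}\label{eq:f}
f=v_jI+O(h),\qquad f=O(1),\qquad\ds_jf=O(h).
\end{equation}

\emph{Shape of $\Phi:=(F^0)^{-1}\circ F$.} Write $\Phi(p)-p=(\delta x,\delta y,\delta z)$ and $\delta u:=2\pi q\,\delta x$. Applying $\tm$ to the identity $F^0\circ\Phi=F^0+f$ gives $n\,\delta x=\tm(f)$. So $N\delta u=O(|f|)$ and $\delta u=O(h^2)$. As $|\varphi_\iota'|\leq C\ds_j$, we get from~\eqref{eq:f}
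\[
N\big(\varphi_\iota(u+\delta u)-\varphi_\iota(u)\big)=O(\ds_j|f|+h^2)=O(h).
\]
The components of index $\iota$ and of index $\geq3$ in the same identity now read $k_\iota\delta y=f_\iota+O(h)$ and $\delta z=(f_3,\dots,f_d)+O(h)$. In other words
\begin{equation}\label{eq:Psi}
\|\Phi-\Psi\|=O(h),\qquad\Psi:=\id+I\,\bar v,\qquad\bar v:=\Big(0,\frac{v_{j,\iota}}{k_\iota},v_{j,3},\dots,v_{j,d}\Big).
\end{equation}
If $u_*=0$ then $\ds_j\geq\frac12$ on $W_8$, so $I=O(h)$ and (3) is proved.

\emph{Injectivity.} We have $\ell_j(\bar v)=\kappa_j\cdot v_j=0$, so $I$ is constant along $\bar v$. Hence $\Psi$ is an automorphism of $\{|u-u_*|<8h\}\times\cc^{d-1}$, with Jacobian $1$ and inverse $\id-I\,\bar v$. For $p\in W_7$ write $\Phi(p)=\Psi(p)+\epsilon$. Then $I(\Phi(p))=I(p+\epsilon)=I(p)+O(h)$ by Cauchy's estimate. Thus
\[
\Theta:=\Psi^{-1}\circ\Phi\qquad\text{satisfies}\qquad\|\Theta-\id\|=O(h)\ \text{ on }W_7 .
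\]
Consequently $\|\DD\Theta-\id\|=O(h)$ on $W_6$. So $\Theta$ is injective on this convex set, $\Theta(W_6)\supset W_5$, and $\det\DD\Theta=1+O(h)$. Since $F=F^0\circ\Psi\circ\Theta$, item (1) follows.

\emph{The map $g$.} The model $g_0$ commutes with translations along $\bar v$. Hence on $W_7$
\[
g_1:=\Psi^{-1}\circ g_0\circ\Psi=g_0+(I-I\circ g_0)\,\bar v .
\]
We claim that $I\circ g_0-I=O(h)$. Under $g_0$ the variable $u$ changes by $O(h^2)$, so $A^\pm$ changes by $O(h)$ by Cauchy's estimate. Since $k_\iota\Omega(c_j)=1$, the form $\ell_j$ changes by the integer $\kappa_{j,\iota}$ plus $O(\ds_j+h^2)$. Its imaginary part stays bounded by $C$, thanks to~\eqref{eq:room}. So $\ee^{\pm2\ii\pi\ell_j}$ changes by $O(\ds_j+h^2)$, and the claim follows from~\eqref{eq:I}.

Therefore $\|g_1-g_0\|=O(h)$, and $g_1\circ\Theta$ maps $W_4$ into $W_5$ by~\eqref{eq:room}. The map $g:=\Theta^{-1}\circ g_1\circ\Theta$ satisfies (2).\qed

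\section{Realization Theorem}\label{sec:realization}

\subsection{Fast approximation by shears}

Density results for groups of shears go back to Anders\'en and Lempert; see~\cite{BTgen} for Hamiltonian maps of tori. We use the same commutator argument, but we need a rate.

\begin{lem}\label{lem:bracket}
Let $X=v\cos2\pi(\kappa\cdot Z+\alpha)$, where $\kappa\in\zz^d\setminus\{0\}$ is not admissible and $\kappa\cdot v=0$. Then $X$ is a sum of two Lie brackets of shear fields, whose frequencies have norm at most $|\kappa|$ and whose amplitudes are at most $C(d)|\kappa||v|^{1/2}$.
\end{lem}

\begin{proof}
Put $\kappa':=\kappa_1e_1$ if $\kappa_1\kappa_2\neq0$, and $\kappa':=e_1$ if $\kappa_1=\kappa_2=0$. Both $\kappa'$ and $\kappa'':=\kappa-\kappa'$ are admissible, and $\kappa''_i\neq0$ for some $i\geq2$. Let $v':=e_i/\kappa_i''$ and $v'':=v-(\kappa''\cdot v)v'$. Then
\[
\kappa'\cdot v'=\kappa''\cdot v''=0,\qquad(\kappa''\cdot v')v''-(\kappa'\cdot v'')v'=v .
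\]
With $\theta':=2\pi\kappa'\cdot Z$ and $\theta'':=2\pi(\kappa''\cdot Z+\alpha)$ this gives
\[
[v'\cos\theta',v''\sin\theta'']+[v'\sin\theta',v''\cos\theta'']=2\pi X .
\]
If $v\neq0$, multiply $v'$ by $|v|^{1/2}$ and divide $v''$ by $2\pi|v|^{1/2}$.
\end{proof}

\begin{prop}\label{prop:approx}
Let $G$ be as in the Realization Theorem, and let $r,A\geq1$. For arbitrarily large $q$ there is $P\in\mathcal S$, of complexity at most $q$, with $\|G\circ P^{-1}-\id\|_{C^r}\leq q^{-A}$.
\end{prop}

\begin{proof}
Let $\delta$ be the inverse of a large integer. We write $X=O_\infty(\delta^a)$ when $\|X\|_{C^s}\leq C_s\delta^a$ for every $s$, with $C_s$ independent of $\delta$. We use two standard consequences of Taylor's formula and of the discrete Gronwall lemma.
\begin{itemize}
\item[(a)] If $M:=\sum_i\|X_i\|_{C^{s+1}}$ is bounded, then all partial compositions of the maps $\id+X_i$ have bounded derivatives up to order $s+1$. The full composition differs from $\id+\sum_iX_i$ by at most $C_sM^2$ in $C^s$.
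\item[(b)] For small shear fields $X'$ and $X''$, a commutator of the two shears differs from $\id+[X',X'']$ by at most $C_s(\|X'\|_{C^{s+2}}+\|X''\|_{C^{s+2}})^3$ in $C^s$.
\end{itemize}

\emph{One step.} Let $E=\id+X$ preserve the volume, with $X=O_\infty(\delta^a)$ and $a\geq1$. From $\det\DD E=1$ we get $\operatorname{div}X=O_\infty(\delta^{2a})$. Project the Fourier coefficient of $X$ of index $\kappa$ orthogonally on $\kappa^\perp$, and discard it if $|\kappa|>1/\delta$. This changes $X$ by $O_\infty(\delta^{2a})$. What remains is a constant plus at most $C\delta^{-d}$ harmonics $v\cos2\pi(\kappa\cdot Z+\alpha)$, at most two for each $\kappa$, with
\[
\kappa\cdot v=0,\qquad|v|\leq C_s\delta^a|\kappa|^{-s}\quad\text{for every }s .
\]
To the constant we associate a translation, and to an admissible harmonic a shear. To any other harmonic we associate the two commutators provided by Lemma~\ref{lem:bracket}. Let $Q$ be the composition of all these maps. The $|v|^{1/2}$ decrease rapidly in $\kappa$, so the errors in (b) add up to $O_\infty(\delta^{3a/2})$. By (a) we obtain $Q=E+O_\infty(\delta^{3a/2})$, that is
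\[
E\circ Q^{-1}=\id+O_\infty(\delta^{3a/2}).
\]
This map again preserves the volume, so the step can be repeated.

\emph{Conclusion.} Let $(G_t)$ be a smooth isotopy from $\id$ to $G$. Replacing $G_t$ by $\eta_{J_t}\circ G_t$, where $J_t:=\det\DD(G_t^{-1})$, we may assume that every $G_t$ preserves the volume. Then $G$ is the composition of the $1/\delta$ maps $G_{(i+1)\delta}\circ G_{i\delta}^{-1}$, which are $\id+O_\infty(\delta)$ uniformly in $i$.

Fix $a>A(d+2)+1$. After a number of steps depending only on $a$, each of these maps is approximated up to $O_\infty(\delta^a)$ by a product of translations and at most $C\delta^{-d}$ shears. These have frequencies at most $1/\delta$ and bounded amplitudes. Let $P$ be the composition of the approximations. The bounds in (a) and a telescopic sum give $G\circ P^{-1}=\id+O_\infty(\delta^{a-1})$. For small $\delta$ the complexity of $P$ is at most $q:=\delta^{-d-2}$, and the error in $C^r$ is at most $q^{-A}$.
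\end{proof}

\subsection{Absorbing the error}

Fix an integer $r\geq1$. It is enough to realize $G$ by smooth conservative maps tending to $\id$ in $C^r$. For large $q$ choose
\[
k:=q^r,\qquad R:=4,\qquad\nu:=k^{2\lceil c\rceil+4r+2},
\]
with $c$ as in Proposition~\ref{prop:effective}. Then~\eqref{eq:hyp} holds and $\nu\geq Ck^c$. Note that $\nu$ is a power of $q$ whose exponent depends only on $r$ and $d$.

Let $A$ be large, to be fixed below in terms of $r$ and $d$. Proposition~\ref{prop:approx} provides, for arbitrarily large $q$, a factorization $G=E\circ P$ with $P$ of complexity at most $q$ and $\|E-\id\|_{C^{r+1}}\leq q^{-A}$. Let $F$ be the Fatou coordinate given by Proposition~\ref{prop:effective} for $P$, with monodromy $\widehat P$. On a strip of width $4k^{-2}$ we have $|g_F-g_\infty|\leq Ck^{-2r-1}$. Moreover $\|g_\infty-\id\|_{C^r}\leq C(k^{-1}+q^rk^{-2})$. Cauchy's estimates yield
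\begin{equation}\label{eq:small}
\|g_F-\id\|_{C^r}\leq C/k .
\end{equation}

Pick a smooth function $\vartheta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,+\infty)$, and set
\[
\mathcal E:=\id+(\vartheta\circ\tm)\,(E-\id).
\]
This map commutes with the translations of $\Lambda$, and $\|\mathcal E-\id\|_{C^{r+1}}\leq Ck^{r+1}q^{-A}$. For large $A$ it is a diffeomorphism of $\rr^d$, and the lift $\widehat G:=E\circ\widehat P$ of $G$ satisfies $\tm\circ\widehat G\leq\tm-2$.

Define $F':=\mathcal E\circ F$ on $\{|x|<\frac34\}$. By Proposition~\ref{prop:effective}(2) and connectedness, $\tm\circ F>3$ for $x\geq\frac14$ and $\tm\circ F<-3$ for $x\leq-\frac14$. So for $\frac14<x<\frac34$
\[
F'(p-e_1)=E\circ\widehat P\circ F(p)=\widehat G(F'(p)).
\]
This identity extends $F'$ to a smooth Fatou coordinate with monodromy $\widehat G$.

Since $E$ commutes with $T_w$, the map $\mathcal E^{-1}\circ T_w\circ\mathcal E$ equals $T_w$ outside $\{|\tm|\leq1\}$. It sends this slab into $\{|\tm|\leq3\}$. Hence on $\{|x|\leq\frac12\}$
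\[
g_{F'}=F^{-1}\circ(\mathcal E^{-1}\circ T_w\circ\mathcal E)\circ F,
\]
and this differs from $g_F$ only where the bounds of Proposition~\ref{prop:effective}(3) apply. Likewise the Jacobian of $F'$ is a constant multiple of the periodic function $J$ which equals $(\det\DD\mathcal E)\circ F$ on $\{|x|\leq\frac12\}$. There $J=1$ outside $\Delta'$, because $E$ preserves the volume. By the chain rule
\[
\|g_{F'}-g_F\|_{C^r}+\|J-1\|_{C^r}\leq Cq^{c'-A},
\]
with $c'$ depending only on $r$ and $d$. Fix $A>c'$ and let $q\to\infty$. By~\eqref{eq:small} and Lemma~\ref{lem:knothe}, the map $\eta_J\circ g_{F'}\circ\eta_J^{-1}$ tends to $\id$ in $C^r$. Proposition~\ref{prop:reduction} shows that it has all the required properties.\qed

\section{Bernoulli Corollary}\label{sec:corollary}

Here $d=2$. Say that a smooth area-preserving diffeomorphism $G$ of a torus has a \textbf{Lyapunov form} if, outside a finite invariant set, there is a continuous field $Q$ of nondegenerate indefinite quadratic forms such that $G^*Q-Q$ is positive definite. The cones $\{Q\geq0\}$ are then continuous and strictly invariant on a connected open set of full measure. We rely on two known results about smooth area-preserving diffeomorphisms of a torus.
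\begin{itemize}
\item (A.~\textsc{Katok} and K.~\textsc{Burns}~\cite[Sections 2 and 4]{KB}.) A diffeomorphism with a Lyapunov form has nonzero exponents almost everywhere and is ergodic.
\item (Ya.~\textsc{Pesin}~\cite[Sections 7 and 8]{Pes}.) A diffeomorphism with nonzero exponents almost everywhere, all of whose powers are ergodic, is Bernoulli.
\end{itemize}

\subsection{A hyperbolic element of $\mathcal S$}

The idea of the next lemma is not new. The slow-down is due to A.~\textsc{Katok}~\cite{Kat}, and stability under finite jet conditions to M.~\textsc{Gerber}~\cite{Ger}; see also~\cite{LL}. We include a proof of the version we need.

\begin{lem}\label{lem:katok}
There are a smooth area-preserving diffeomorphism $G_0$ of $\TT^2$, isotopic to the identity, and a set $\Sigma$ of six fixed points with the following property. Every smooth area-preserving diffeomorphism which is $C^5$-close enough to $G_0$, and has the same $4$-jets at $\Sigma$, has a Lyapunov form.
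\end{lem}

\begin{proof}
We start with W.~\textsc{Thurston}'s construction~\cite{Thu}. The circles of radius $\frac25$ centered at $(0,0)$ and $(\frac12,\frac12)$ meet at eight points of $\TT^2$. They cut the torus into four bigons, two quadrilaterals and two octagons. The dual decomposition consists of eight squares. Declaring them unit squares defines a flat structure with linear holonomy $\pm\id$, with a cone point of angle $m\pi$ in each $2m$-gon. Let $\Sigma$ be the set of the six points with $m\in\{1,4\}$.

Each circle is the core of a flat cylinder of circumference $8$ and height $1$. The Dehn twists in these cylinders are affine, and they are homotopic to the identity since the circles bound discs. Taken in opposite directions, their product has linear part
\[
\pm\begin{pmatrix}1&8\\0&1\end{pmatrix}\begin{pmatrix}1&0\\8&1\end{pmatrix},
\]
which is hyperbolic. Use flat coordinates $\omega=\omega_1+\ii\omega_2$ along its eigendirections. Some power $\Upsilon$ of the product has linear part $\pm\operatorname{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$, and fixes each point of $\Sigma$ with its separatrices. Near such a point $\Upsilon$ is the time-$\log\lambda$ map of $\dot\omega=\overline\omega$.

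Near each point of $\Sigma$ replace this field by $\dot\omega=\theta(|\omega|)\,\overline\omega$. Here $\theta$ is smooth, positive and nondecreasing on $(0,\infty)$, equals $1$ outside a small neighborhood of $0$, and $\theta(s)=s^{2m/(m+2)}$ near $0$. We obtain a homeomorphism $G_0$, homotopic to the identity, which preserves $\dd\omega_1\wedge\dd\omega_2/\theta$.

At the cone point take as a smooth chart the variable $\zeta$ defined by
\[
|\omega|^2=|\zeta|^{m+2},\qquad\arg\omega=\frac m2\arg\zeta .
\]
Near $0$ we have $\theta=|\zeta|^m$, and the invariant form is $\frac{m(m+2)}4$ times the Euclidean area in $\zeta$. The field has Hamiltonian $\omega_1\omega_2=\frac12|\zeta|^2\Im(\zeta^m)$, a homogeneous polynomial of degree $m+2$. So $G_0$ is a smooth diffeomorphism preserving a smooth area form, and $G_0(\zeta)-\zeta$ vanishes to order $m+1$. By Lemma~\ref{lem:knothe} we may identify the surface, with its normalized area, with the standard $\TT^2$. Being homotopic to the identity on a surface, $G_0$ is smoothly isotopic to it.

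Let $Q:=\dd\omega_1^2-\dd\omega_2^2$, which is well defined off $\Sigma$. For a tangent vector $\xi$ carried by the slowed-down flow, a direct computation in the flat coordinates gives
\[
\frac{\dd}{\dd t}Q(\xi)=2\theta\,(\xi_1^2+\xi_2^2)+\frac{2\theta'}{|\omega|}(\omega_1\xi_1+\omega_2\xi_2)^2\geq2\theta\,(\xi_1^2+\xi_2^2).
\]
The form $\Upsilon^*Q-Q$ is positive definite as well. Hence $G_0^*Q-Q$ is positive definite off $\Sigma$. Near $\Sigma$ the flat metric is comparable to $|\zeta|^m|\dd\zeta|^2$, so that
\[
G_0^*Q-Q\geq|\zeta|^{2m}|\dd\zeta|^2/C .
\]

Let $G$ be $\varepsilon$-close to $G_0$ in $C^5$, with the same $4$-jets at $\Sigma$. As $m\leq4$, we have $|G-G_0|\leq C\varepsilon|\zeta|^{m+1}$ and $|\DD G-\DD G_0|\leq C\varepsilon|\zeta|^m$. The coefficients of $Q$ in the chart $\zeta$ are homogeneous of degree $m$ and smooth off $0$. Therefore
\[
|G^*Q-G_0^*Q|\leq C\varepsilon|\zeta|^{2m}|\dd\zeta|^2 .
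\]
For small $\varepsilon$ the form $G^*Q-Q$ is thus positive definite on a fixed punctured neighborhood of $\Sigma$. It is so elsewhere by compactness.
\end{proof}

\begin{prop}\label{prop:hyperbolic}
Some $G\in\mathcal S$ has a Lyapunov form.
\end{prop}

\begin{proof}
Let $\mathcal J$ be the manifold of $4$-jets at $\Sigma$ of area-preserving germs with pairwise distinct targets. Area-preserving diffeomorphisms act on it by left composition. Trigonometric polynomials realize arbitrary $5$-jets at six points, so their Hamiltonian fields span every tangent space of $\mathcal J$. By Lemma~\ref{lem:bracket}, finitely many shear fields and their brackets span the tangent space at the jet of $G_0$.

The local form of the Chow--Rashevskii theorem~\cite[Chapter~2]{Mon} then gives an integer $L$ with the following property. For every $\varepsilon>0$, the compositions of $L$ flows of these fields, for times in $(-\varepsilon,\varepsilon)$, carry the jet of $G_0$ onto a neighborhood of it. By Proposition~\ref{prop:approx} there is $P_1\in\mathcal S$, arbitrarily $C^5$-close to $G_0$, whose jet lies in this neighborhood. So $P_1$ has the same jet as $P_2\circ G_0$, where $P_2\in\mathcal S$ is $C\varepsilon$-close to $\id$ in $C^5$. For small $\varepsilon$, Lemma~\ref{lem:katok} applies to $G:=P_2^{-1}\circ P_1$.
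\end{proof}

\subsection{Proof of the corollary}

We may assume that $T=T_{\beta/L}$ with $\beta\in\zz^2$ and $L\geq1$ an integer. Take $G$ as in Proposition~\ref{prop:hyperbolic}, and let $g=g_F$ be given by the Synthesis Theorem for $(G,L\rho,\varepsilon)$. The map
\[
g'(p):=\frac{\beta+g(Lp)}L
\]
preserves the area of $\TT^2$ and is $\varepsilon$-close to $T$ on $\BB_\rho$. The exponents of $G$ are nonzero almost everywhere. The return time is bounded, and so are the derivatives of the rescaling map and of its inverse. Hence the exponents of $g$, and those of $g'$, are nonzero almost everywhere.

Let $\mathcal G$ be the abelian group of transformations of $\rr^2$ generated by $g$ and the integer translations. The coordinate $F$ conjugates it to the group generated by $\widehat G$ and the integer translations. A subgroup of finite index in the latter contains $\widehat G^l$ and $l\zz^2$ for some $l\geq1$. The Lyapunov form of $G$ lifts to one for $\widehat G^l$ acting on $\rr^2/l\zz^2$, so this map is ergodic. Hence every subgroup of finite index in $\mathcal G$ acts ergodically on $\rr^2$.

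For $i\geq1$ we apply this to the subgroup generated by $L\zz^2$ and $(T_\beta\circ g)^i$. It shows that $(g')^i$ is ergodic. By Pesin's theorem $g'$ is Bernoulli.\qed

\end{document}
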